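\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\si{\sigma}
\def\ep{\varepsilon}
\def\La{\Lambda}
\def\cC{\mathcal C}
\def\cA{\mathcal A}
\def\cE{\mathcal E}
\def\one{\mathbf 1}
\DeclareMathOperator{\Cov}{Cov}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Approximate zero-one laws and sharpness in the external field
for ferromagnets on transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Exponential decay of correlations in the Ising model away from its phase transition is proved with tools, such as the Lee--Yang theorem, that most ferromagnets lack. We prove a substitute that uses only monotonicity. It holds for every ferromagnetic pair interaction with finitely many spin values, on every quasi-transitive graph, at every temperature.

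At each value $h$ of the external field there are two possibilities. Either the plus state has exponentially decaying correlations near $h$, is approached exponentially fast from plus boundary conditions, and has a smooth magnetization. Or the magnetization jumps at $h$, the susceptibility is infinite at $h$, or the susceptibility jumps by at least $1/(2D)$, where $D$ is the maximal degree.

It follows that a field is non-critical exactly when the susceptibility is finite and equals the derivative of the magnetization, and that the critical fields form a closed null set. The result includes the coexistence regime on nonamenable graphs. On amenable graphs it gives a finitary representation with exponential tails at almost every field.
\end{abstract}

\section{Introduction}

Russo \cite{Ru} observed that the sharpness of a percolation transition can be derived from an approximate zero-one law. Van den Berg \cite{Be08}, using Talagrand's version \cite{Ta} of this law, carried the idea over to dependent models in the plane. His theorem applies when the spins have a suitable finitary representation in terms of i.i.d.\ variables. His main example is the high-temperature Ising model, and he expressed the hope that many other models would turn out to have such a representation.

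The percolation side of this programme has since been understood much better. Duminil-Copin, Raoufi and Tassion \cite{DRT} extended the decision-tree inequality of O'Donnell, Saks, Schramm and Servedio \cite{OSSS} to monotonic measures. They deduced subcritical sharpness on general transitive graphs, with no mixing assumption. For Bernoulli percolation, supercritical sharpness is now also known on all transitive graphs \cite{DERST}.

The other side, the existence of the representation, is a question about the spin system itself. By \cite{MO,BS,HS} it comes down to showing that the influence of boundary conditions decays exponentially. For the Ising model at high temperature this follows from \cite{ABF}. Outside perturbative regimes, the proofs we know for other ferromagnets rest on special structure, of one of two kinds.

The first is the Lee--Yang property \cite{LY}, which gives exponential decay in a non-zero field \cite{PL,FR,Ot}. The second is spin-flip symmetry at zero field. Here the inequalities of Simon and Lieb \cite{Si,Li} show that a finite susceptibility forces exponential decay, and sharpness in the temperature has recently been proved for large classes of even single-spin distributions \cite{PV,EHL}. (See \cite{GKPPS} for the ordered phase.)

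A general ferromagnet has neither property. It can have several transitions, at fields that are not singled out by any symmetry. On $\Z^d$, convexity gives uniqueness of the Gibbs measure outside a countable set of fields \cite{LM}, but no exponential rate. On nonamenable graphs uniqueness can fail on a whole interval of fields \cite{JS}. There, even for the Ising model, the plus state in a negative field is out of reach of the Lee--Yang theorem.

In this paper we show (Theorem \ref{main}) that in all these situations a failure of exponential decay is detected by the magnetization $m$ and the susceptibility $\chi$. If both are continuous at $h$, and $\chi(h)$ is finite, then correlations decay exponentially near $h$ and $m$ is infinitely differentiable there. In this sense a ferromagnet has no transition of order higher than two in the field. Moreover, at each critical field the relation $m'=\chi$ fails by at least a universal amount. In particular there is no interval of critical fields, and no set of them of positive measure.

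\smallskip\noindent
The proof has three ingredients.

\noindent
(a) Disagreement percolation between two independent copies of the system. It goes back to van den Berg \cite{Be93}. We use Sheffield's exact version, cluster swapping \cite{Sh} (see also \cite{AHP}), with different fields $a<b$ in the two copies.

\noindent
(b) The decision-tree inequality of \cite{OSSS,DRT}, in the two-function form used by Hutchcroft \cite{Hu}. We apply it twice. One application follows \cite{DRT,Hu} and shows that disagreement percolation has a sharp transition.

\noindent
(c) The other application is the main new step. Usually the inequality bounds the influences on a connection event from below. We let the connection event be the function that the decision tree computes, and take for the second function the conditional mean of a spin given the exterior of a ball. This gives a \emph{linear} inequality $\theta\le\lambda\theta$ for the percolation probability, in which $\lambda$ is essentially the long-range part of the susceptibility. It takes the place of the Simon--Lieb inequality, and it involves no comparison of surface with volume.

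\smallskip
Section 2 contains the statements and examples. Section 3 develops the three ingredients, and in Section 4 we prove the theorem and its corollaries. Apart from standard facts about monotone Gibbs measures, the proof of the theorem is self-contained.

\section{Statement of the main theorem and some corollaries}

\subsection{Terminology and set-up}

Let $G=(V,E)$ be an infinite connected graph with maximal degree $D<\infty$. Let $\Gamma$ be a group of automorphisms of $G$ with finitely many orbits on $V$, and let $T\subset V$ contain one vertex from each orbit. We write $B(x,n)$ for the ball of radius $n$ around $x$, and $\partial A$ for the outer vertex boundary of a set $A$.

The spins take values in $\{0,\dots,q\}$, where $q\ge1$. The model is given by real functions $U_x(i)$, $x\in V$, and $W_{xy}(i,j)=W_{yx}(j,i)$, $xy\in E$, which are invariant under $\Gamma$. The temperature is absorbed in these functions. We assume that the interaction is \emph{ferromagnetic}:
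\begin{equation}\label{ferro}
W_{xy}(i,j)+W_{xy}(i',j')\ge W_{xy}(i,j')+W_{xy}(i',j)
\quad\text{for } i\ge i',\ j\ge j'.
\end{equation}
Pair interactions of any finite range are covered by adding edges to $G$.

For a finite $\La\subset V$, a configuration $\zeta$ and a field $h\in\R$, let $\mu^\zeta_{\La,h}$ be the probability measure on the configurations $\si$ that equal $\zeta$ outside $\La$, with weights proportional to
\[
\exp\Big(\sum_{xy\in E:\ \{x,y\}\cap\La\ne\emptyset}W_{xy}(\si_x,\si_y)
+\sum_{x\in\La}\big(U_x(\si_x)+h\si_x\big)\Big).
\]
We write $+$ for $\zeta\equiv q$ and $-$ for $\zeta\equiv0$. The \emph{plus state} is $\mu_h=\lim_{\La\uparrow V}\mu^+_{\La,h}$. It is a $\Gamma$-invariant, tail-trivial Gibbs measure. Its magnetization and susceptibility are
\[
m(h)=\sum_{x\in T}\mu_h(\si_x),\qquad
\chi(h)=\sum_{x\in T}\sum_{y\in V}\Cov_h(\si_x,\si_y)\in[0,\infty].
\]
The function $m$ is non-decreasing, and all terms of $\chi$ are non-negative. We put
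\[
\chi(h-)=\liminf_{a\uparrow h}\chi(a),\qquad \chi(h+)=\liminf_{b\downarrow h}\chi(b).
\]

\begin{defn}
A field $h$ is \emph{regular} if there are an open interval $I\ni h$ and constants $C,c>0$ such that, for all $h'\in I$, $x\in V$ and $n\ge0$,
\begin{align}
\mu^+_{B(x,n),h'}(\si_x)-\mu_{h'}(\si_x)&\le Ce^{-cn},\label{reg1}\\
\sum_{y\notin B(x,n)}\Cov_{h'}(\si_x,\si_y)&\le Ce^{-cn}.\label{reg2}
\end{align}
Otherwise $h$ is \emph{critical}. The set of critical fields is denoted by $K$.
\end{defn}

On graphs of exponential growth, \eqref{reg2} is stronger than exponential decay of the individual covariances.

\subsection{The main theorem and some special cases}

\begin{thm}\label{main}
Let $h\in\R$.

\noindent
(a) If $h$ is regular, then $m$ is infinitely differentiable in a neighbourhood of $h$, and $m'=\chi$ there.

\noindent
(b) If $h$ is critical, then $m$ is discontinuous at $h$, or $\chi(h)=\infty$, or
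\begin{equation}\label{jump}
\chi(h-)+\chi(h+)\ \ge\ 2\chi(h)+\frac1D.
\end{equation}
\end{thm}

\begin{cor}\label{cor1}
(a) The following are equivalent:
\begin{itemize}
\item[(i)] $h$ is regular;
\item[(ii)] $m$ and $\chi$ are continuous at $h$, and $\chi(h)<\infty$;
\item[(iii)] $m$ is differentiable at $h$, and $m'(h)=\chi(h)<\infty$.
\end{itemize}
(b) At every critical field,
\[
\liminf_{\ep\downarrow0}\frac{m(h+\ep)-m(h-\ep)}{2\ep}\ \ge\ \chi(h)+\frac1{2D}.
\]
(c) The set $K$ is closed and has Lebesgue measure zero.
\end{cor}

Replacing $\si$ by $q-\si$ preserves \eqref{ferro}. So the same results hold for the minus state $\mu^-_h$, with its own critical set $K^-$.

\begin{cor}\label{cor2}
Let $h$ lie outside the closed null set $K\cup K^-$. If $G$ is amenable, the Gibbs measure at $h$ is unique. On any $G$, if the Gibbs measure at $h$ is unique, then there are $C,c>0$ with
\begin{equation}\label{wm}
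\mu^+_{B(x,n),h}(\si_x)-\mu^-_{B(x,n),h}(\si_x)\le Ce^{-cn}\qquad(x\in V,\ n\ge0),
\end{equation}
and $\mu_h$ is a finitary $\Gamma$-factor of an i.i.d.\ process whose coding radius has an exponential tail.
\end{cor}

\subsubsection{Special cases}

{\bf Ferromagnets without symmetry.} Take $W_{xy}(i,j)=J_{xy}\,ij$ with $J_{xy}\ge0$, and arbitrary $U_x$. This includes the Ising model in a periodic field that changes sign, and the Blume--Capel model at all values of its parameters. After reversing the spins on one sublattice, it also includes the Ising antiferromagnet on a bipartite graph in a fixed uniform field; then $h$ is the staggered field. The choice $q=2$, $W_{xy}(i,j)=-\beta\one\{|i-j|=2\}$ is the soft-core Widom--Rowlinson model.

Some exceptional set is unavoidable. For uncoupled planar Ising layers in $\Z^3$ at low temperature, with a field that is periodic in the layer index, $K$ can be made to contain any given finite set.

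\medskip\noindent
{\bf The Ising model on a nonamenable graph.} At low temperature the plus and minus states remain distinct for some non-zero fields \cite{JS}. Theorem \ref{main} makes no uniqueness assumption, so it describes the plus state along its whole branch, including the part where the field opposes it.

\medskip\noindent
{\bf Remarks:} (i) We do not know whether \eqref{jump} can occur with $m$ continuous at $h$ and $\chi(h)<\infty$. If it cannot, then $\chi$ is infinite at every critical field where $m$ is continuous. We also do not prove that $K$ is countable, or that $m$ is analytic off $K$.

\noindent
(ii) Quasi-transitivity cannot simply be dropped. If in the layered example the fields of the layers are dense in an interval, then the uniform bound \eqref{reg1} fails for an interval of $h$. Random environments are not covered by our proof.

\noindent
(iii) The representation required in \cite{Be08} is also finite-valued and uniform over all $h\in\R$. Corollary \ref{cor2} does not assert these two features. Uniformity is false as soon as $K$ is non-empty.

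\section{Preliminaries}

\subsection{Positive association}

We recall the standard consequences of \eqref{ferro}; see \cite{GHM}. The measure $\mu^\zeta_{\La,h}$ is stochastically increasing in $\zeta$ and in the field, also when the field depends on the vertex. Hence $\mu^+_{\La,h}$ decreases as $\La$ grows.

Call a strictly positive probability measure on a finite product $\prod_i\{0,\dots,q_i\}$ \emph{monotonic} if the conditional law of each coordinate, given any set of other coordinates, is stochastically increasing in their values. A monotonic measure is positively associated, and conditional expectations of increasing functions, given some of the coordinates, are increasing. Monotonicity is preserved by taking products, and by reversing the order in all coordinates. The marginals of $\mu_h$ on finite sets, and those of $\mu^+_{\La,h}$ on subsets of $\La$, are monotonic. Their one-site conditional probabilities are bounded away from $0$, uniformly for $h$ in a bounded interval.

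Let $A$ be finite, let $M_A=\sum_{y\in A}\si_y$, and let $f$ be an increasing local function. Changing the field only on $A$, and passing to the limit from finite volume, we get
\begin{equation}\label{tilt}
\mu_{h+\delta}(f)\ \ge\ \frac{\mu_h(fe^{\delta M_A})}{\mu_h(e^{\delta M_A})}\qquad(\delta>0),
\end{equation}
and the reverse inequality for $\delta<0$. Thus the lower right derivative of $m$ at $h$ is at least $\chi(h)$. The function $\chi$ is Borel, because expectations of increasing local functions are monotone in $h$. Therefore
\begin{equation}\label{intchi}
\int_a^b\chi(h)\,dh\le m(b)-m(a)\qquad(a<b).
\end{equation}
In a monotone coupling of $\mu_h$ and $\mu_{h'}$, the spins at a given vertex differ with probability at most $|m(h)-m(h')|$. So if $m$ is continuous at $h$, then $\mu_{h'}\to\mu_h$ weakly as $h'\to h$.

Next we separate the long-range part of the susceptibility. For $R\ge0$ let
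\[
f_{x,R,h}(\si)=\mu^\si_{B(x,R),h}(\si_x),\qquad
\eta_R(h)=\sum_{x\in T}\sum_{y\in V}\Cov_h(f_{x,R,h},\si_y).
\]
The function $f_{x,R,h}$ is the conditional mean of the spin at $x$, given the spins outside $B(x,R)$. It is increasing and depends only on the spins in $\partial B(x,R)$.

\begin{lem}\label{split}
We have $\chi=\chi_R+\eta_R$, where $\chi_R$ is finite, non-negative, and continuous at every continuity point of $m$. If $\chi(h)<\infty$, then $\eta_R(h)\to0$ as $R\to\infty$.
\end{lem}

\begin{proof}
Condition on the spins outside $B(x,R)$. This writes $\Cov_h(\si_x,\si_y)$ as the sum of $\Cov_h(f_{x,R,h},\si_y)$ and the mean conditional covariance. Both terms are non-negative. The second vanishes unless $y\in B(x,R)$, and it is the $\mu_h$-expectation of a local function that depends continuously on $h$. Summing over $x$ and $y$ gives the first statement.

By tail triviality and reverse martingale convergence, $f_{x,R,h}\to\mu_h(\si_x)$ almost surely as $R\to\infty$. So each term of $\eta_R(h)$ tends to $0$, while it is bounded by the corresponding term of $\chi(h)$.
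\end{proof}

\subsection{An approximate zero-one law}

A \emph{decision tree} reveals the coordinates of a configuration one at a time. It chooses the next coordinate, or decides to stop, according to the values seen so far. For $\{0,1\}$-valued coordinates the next lemma is due to Duminil-Copin, Raoufi and Tassion \cite{DRT}; see \cite{Hu} for this form. We need more than two values, so we give their proof in this setting.

\begin{lem}\label{osss}
Let $\pi$ be a monotonic measure on $\prod_{i\in J}\{0,\dots,q_i\}$, and let $f$ be increasing. Let $g$ be a $\{0,1\}$-valued function that is determined by a decision tree, and let $\delta_i$ be the probability that this tree reveals $i$. Then
\[
\Cov_\pi(f,g)\le\sum_{i\in J}\delta_i\Cov_\pi(f,\omega_i).
\]
\end{lem}

\begin{proof}
Let $n=|J|$. For an enumeration $v=(v_1,\dots,v_n)$ of $J$ and $w\in[0,1]^n$, build a configuration $\Psi_v(w)$ as follows: coordinate $v_s$ is the $w_s$-quantile of its conditional law, given the values already assigned to $v_1,\dots,v_{s-1}$. By monotonicity, $\Psi_v$ is increasing.

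Let $X,Y$ be independent and uniform on $[0,1]^n$. Run the tree, using $X_s$ to sample the coordinate revealed at step $s$. Let $\tau$ be the number of steps, and list the unrevealed coordinates afterwards in a fixed order. This gives a random enumeration $v$ for which $v_s$ and $\{s\le\tau\}$ are determined by $X_1,\dots,X_{s-1}$. For $0\le t\le n$ put
\[
\omega^t=\Psi_v(w^t),\qquad
w^t_s=\begin{cases}X_s&\text{if }t<s\le\tau,\\ Y_s&\text{otherwise.}\end{cases}
\]
Condition on $X_1,\dots,X_t$. Each step in the construction of $\omega^t$ then uses a fresh uniform variable, at a coordinate that is determined by the past. So the $\pi$-probability of any fixed configuration, conditional on the values assigned so far, is a martingale. It follows that
\begin{equation}\label{fresh}
\text{given }X_1,\dots,X_t,\text{ the law of }\omega^t\text{ is }\pi.
\end{equation}
In particular $\omega^0$ and $\omega^n$ have law $\pi$, and $\omega^n$ is independent of $X$, whereas $g(\omega^0)$ is a function of $X$. Hence
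\[
\Cov_\pi(f,g)=\E\big[(f(\omega^0)-f(\omega^n))(g(\omega^0)-\tfrac12)\big]
\le\tfrac12\sum_{t=1}^n\E|f(\omega^{t-1})-f(\omega^t)|.
\]

If $t>\tau$, then $\omega^{t-1}=\omega^t$. Now condition on $X_1,\dots,X_{t-1}$, and suppose that $t\le\tau$ and $v_t=i$. The configurations $\omega^{t-1}$ and $\omega^t$ are ordered, and they coincide if they agree at $i$. Since the values are integers,
\[
|f(\omega^{t-1})-f(\omega^t)|\le\big(f(\omega^{t-1})-f(\omega^t)\big)\big(\omega^{t-1}_i-\omega^t_i\big).
\]
Expand the product. By \eqref{fresh}, the two diagonal terms have conditional mean $\pi(f\omega_i)$. For the cross terms, fix all of $X$. Both factors are then increasing in $Y$, so Harris' inequality gives
\begin{align*}
\E[f(\omega^{t-1})\,\omega^t_i\mid X]&\ge\E[f(\omega^{t-1})\mid X]\ \E[\omega^t_i\mid X],\\
\E[f(\omega^t)\,\omega^{t-1}_i\mid X]&\ge\E[f(\omega^t)\mid X]\ \E[\omega^{t-1}_i\mid X].
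\end{align*}
In both lines the last factor depends only on $X_1,\dots,X_t$. In the first line it therefore equals $\pi(\omega_i)$, by \eqref{fresh}. In the second line, average first over $X_{t+1},\dots,X_n$ and then over $X_t$, using \eqref{fresh} each time. We find that both cross terms have conditional mean at least $\pi(f)\pi(\omega_i)$. So the conditional mean of $|f(\omega^{t-1})-f(\omega^t)|$ is at most $2\Cov_\pi(f,\omega_i)$. Summing over $t$ and $i$ completes the proof.
\end{proof}

\subsection{Disagreement clusters}

Let $\si,\si'$ be two spin configurations, and put $t_x=\si_x-\si'_x$. For an edge $e=xy$ let
\[
P_e=W_{xy}(\si_x,\si_y)+W_{xy}(\si'_x,\si'_y),\qquad
Q_e=W_{xy}(\si_x,\si'_y)+W_{xy}(\si'_x,\si_y).
\]
Take independent uniform variables $u_e\in[0,1]$, and declare $e$ \emph{open} if
\[
u_e<1-e^{-\max(P_e-Q_e,0)}.
\]
The right side takes only finitely many positive values, say $\kappa$ of them, and they are all less than $1$. So only the number $\xi_e\in\{0,\dots,\kappa\}$ of these values that exceed $u_e$ matters. The $\xi_e$ are i.i.d.\ and take each value with positive probability.

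Let $\cC_x$ be the open cluster of $x$. By \eqref{ferro}, an edge $xy$ can be open only if $t_xt_y>0$. Thus $t$ has a constant sign on each cluster, and we speak of \emph{positive} and \emph{negative} clusters. (A vertex with $t_x=0$ is isolated.) Put $\cC^+_x=\cC_x$ if $t_x>0$, and $\cC_x^+=\emptyset$ otherwise. On $\{t_x>0,\,t_y>0\}$, the difference $P_e-Q_e$ is increasing in $(\si,-\si')$, again by \eqref{ferro}. Hence
\begin{equation}\label{incr}
\cC^+_x\text{ is an increasing function of }(\si,-\si',\xi).
\end{equation}

The following is Sheffield's cluster swapping \cite{Sh}, with two different fields.

\begin{lem}\label{swap}
Let $\si$ and $\si'$ be independent, and suppose that they satisfy the Gibbs property in a finite set $\La$, with fields $b$ and $a$ respectively. Condition on both configurations outside $\La$, and on the states of the edges not touching $\La$. Consider a configuration of the remaining spins and edge states, and let $A\subset\La$ be a union of its clusters. Exchanging $\si$ and $\si'$ on $A$, while keeping the edge states, multiplies the probability of the configuration by
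\[
\exp\Big(-(b-a)\sum_{y\in A}t_y\Big).
\]
\end{lem}

\begin{proof}
In the joint weight, a closed edge contributes $e^{\min(P_e,Q_e)}$ and an open edge contributes $e^{P_e}-e^{\min(P_e,Q_e)}$. An exchange at one endpoint interchanges $P_e$ and $Q_e$, and an exchange at both endpoints changes neither. No open edge has exactly one endpoint in $A$, so all edge weights are preserved. So are the terms $U_y(\si_y)+U_y(\si'_y)$. Only the terms $b\si_y+a\si'_y$ change, and they give the stated factor.
\end{proof}

Let $\P_{a,b}$ be the law of independent $\si\sim\mu_b$, $\si'\sim\mu_a$ and $\xi$. Define
\[
\theta(a,b)=\max_{x\in T}\P_{a,b}(|\cC^+_x|=\infty).
\]
By \eqref{incr}, $\theta$ is increasing in $b$ and decreasing in $a$.

\begin{lem}\label{noneg}
If $a<b$, then $\P_{a,b}$-almost surely there is no infinite negative cluster.
\end{lem}

\begin{proof}
First take $\si\sim\mu^+_{\La,b}$ and $\si'\sim\mu^+_{\La,a}$. Then $t=0$ outside $\La$, so every negative cluster lies in $\La$. By Lemma \ref{swap}, the probability that $\cC_x$ is negative and has at least $n$ vertices is at most $e^{-(b-a)n}$. This event is local, so the bound persists as $\La\uparrow V$.
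\end{proof}

\subsection{Finite-size criterion}

\begin{prop}\label{crit}
Let $a<b$ and $R\ge0$. If
\begin{equation}\label{critcond}
D\big(\eta_R(a)+\eta_R(b)\big)+D^{R+1}\big(m(b)-m(a)\big)<1,
\end{equation}
then $\theta(a,b)=0$.
\end{prop}

\begin{proof}
We work under $\P_{a,b}$ and write $\theta=\theta(a,b)$. Choose $x\in T$ with $\P(|\cC_x^+|=\infty)=\theta$, and let $B=B(x,R)$. Let $\cE$ be the event that an infinite positive cluster meets $\partial B$. Since $|\partial B|\le D^{R+1}$,
\begin{equation}\label{PE}
\P(\cE)\le D^{R+1}\theta.
\end{equation}
We estimate $\E[t_x\one_\cE]$ from below and from above.

If $\cC_x$ is infinite, then it is positive by Lemma \ref{noneg}, so $\cE$ occurs and $t_x\ge1$. If $\cC_x$ is a given finite set, the exchange on that set reverses the sign of $t_x$ and does not affect $\cE$. By Lemma \ref{swap}, the configuration with $t_x>0$ is the more likely of the two. So finite clusters make a non-negative contribution, and
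\begin{equation}\label{lower}
\theta\le\E[t_x\one_\cE].
\end{equation}

By considering the last visit of an infinite self-avoiding path to $\partial B$, we see that $\cE$ occurs if and only if some vertex of $\partial B$ starts an infinite positive open path that avoids $B$. So $\cE$ does not depend on the spins in $B$. Put
\[
F=f_{x,R,b}(\si)-f_{x,R,a}(\si').
\]
This function is increasing in $(\si,-\si')$, and $0\le\E F\le m(b)-m(a)$. The Gibbs property of both copies and \eqref{PE} give
\begin{equation}\label{dlr}
\E[t_x\one_\cE]=\E[F\one_\cE]\le\Cov(F,\one_\cE)+D^{R+1}\big(m(b)-m(a)\big)\theta.
\end{equation}

It remains to bound the covariance. For $n>R+1$, let $\Sigma_n$ be the set of vertices at distance $n$ from $x$. Let $\cE_n$ be the event that a positive open path in $B(x,n)\setminus B$ joins $\partial B$ to $\Sigma_n$. These events decrease to $\cE$.

The following decision tree determines $\cE_n$. Reveal both spins at every vertex of $\Sigma_n$. Whenever a vertex is found to be joined to $\Sigma_n$ by a positive open path in $B(x,n)\setminus B$ (possibly of length zero), reveal the variables of its edges and the spins of its neighbours, inside $B(x,n)$. Let $\delta_n(y)$ be the probability that the spins at $y$ are revealed. If $y\notin\Sigma_n$, this requires that a neighbour of $y$ has a positive cluster that reaches $\Sigma_n$. Hence, for each fixed $y$,
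\[
\limsup_{n\to\infty}\delta_n(y)\le D\theta.
\]
Apply Lemma \ref{osss} to the law of $(\si,q-\si',\xi)$ in $B(x,n)$, which is monotonic. The edge variables are independent of $F$, so they do not contribute, and
\[
\Cov(F,\one_{\cE_n})\le\sum_y\delta_n(y)\big(\Cov_b(f_{x,R,b},\si_y)+\Cov_a(f_{x,R,a},\si_y)\big).
\]
The covariances on the right are non-negative. Their sum is at most $\eta_R(a)+\eta_R(b)$, which is finite by \eqref{critcond}. Since $\delta_n\le1$, we may take the upper limit inside the sum, and obtain
\begin{equation}\label{covbound}
\Cov(F,\one_\cE)\le D\theta\big(\eta_R(a)+\eta_R(b)\big).
\end{equation}
Together, \eqref{lower}, \eqref{dlr} and \eqref{covbound} say that $\theta\le\lambda\theta$, where $\lambda<1$ is the left side of \eqref{critcond}.
\end{proof}

\subsection{Exponential tails}

Fix $h$. For $s\ge0$ let $\P^s_{x,n}$ be the law of independent
\[
\si\sim\mu^+_{B(x,2n),h+s},\qquad\si'\sim\mu_{h-s},\qquad\xi.
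\]
Only the first copy receives a boundary condition. This choice is what allows us to treat the coexistence regime. Put
\[
\psi_n(s)=\sum_{x\in T}\P^s_{x,n}(|\cC^+_x|\ge n),\qquad
S_n(s)=1+\sum_{k=1}^{n-1}\psi_k(s).
\]
By \eqref{incr}, these functions are non-decreasing in $s$. The next proof adapts the arguments of \cite{DRT,Hu}.

\begin{prop}\label{tails}
If $\ep>0$ and $\theta(h-\ep,h+\ep)=0$, then there are $C,c>0$ such that $\psi_n(\ep/2)\le Ce^{-cn}$ for all $n\ge1$.
\end{prop}

\begin{proof}
We first show that there is a $c_1>0$ such that, for all $n$ and almost all $s\in[0,\ep]$,
\begin{equation}\label{diffineq}
\psi_n'\ge c_1\Big(\frac n{S_n}-4\Big)\psi_n.
\end{equation}
Fix $x\in T$, and write $\P=\P^s_{x,n}$ and $\La=B(x,n)$. The event $\cA=\{|\cC^+_x|\ge n\}$ depends only on the variables in $\La$. Constants $C_i$ below do not depend on $x$, $n$ or $s$.

Let $z\in\La$ and $2k\le n$. Then $B(z,2k)\subset B(x,2n)$, so $\P(|\cC^+_z|\ge k)\le\psi_k$ by \eqref{incr}. These probabilities decrease in $k$, and therefore
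\[
\sum_{k=1}^n\P(|\cC^+_z|\ge k)\le1+2\sum_{1\le k\le n/2}\psi_k\le2S_n.
\]
Mark each vertex of $\La$ independently with probability $1-e^{-1/n}$. Call $z$ \emph{reached} if a positive open path in $\La$, possibly of length zero, joins it to a marked vertex. Then
\[
\P(z\text{ is reached})\le\frac1n\,\E\min(|\cC^+_z|,n)\le\frac{2S_n}n.
\]
Let $g$ be the indicator that $x$ is reached. Given $\cA$, it equals $1$ with probability at least $1-e^{-1}>1/2$. So
\begin{equation}\label{covlow}
\Cov(\one_\cA,g)\ge\P(\cA)\Big(\frac12-\frac{2S_n}n\Big).
\end{equation}

Given the marks, $g$ is determined by exploring the positive clusters in $\La$ of the marked vertices. A spin is revealed only if its vertex is marked or has a reached neighbour. An edge variable is revealed only if an endpoint is reached. Averaged over the marks, each variable is thus revealed with probability at most $C_1S_n/n$. We apply Lemma \ref{osss} for fixed marks and then average. As $\cA$ is independent of the marks, we get
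\begin{equation}\label{covup}
\Cov(\one_\cA,g)\le\frac{C_1S_n}n\Big(\sum_{y\in\La}\Cov(\one_\cA,\si_y-\si'_y)+\sum_{e\subset\La}\Cov(\one_\cA,\xi_e)\Big).
\end{equation}

The sum over edges can be absorbed in the sum over vertices. Call a variable \emph{pivotal} if, with the other variables in $\La$ fixed, $\one_\cA$ is not constant as a function of it. Clearly $\Cov(\one_\cA,\xi_e)\le\kappa\,\P(\xi_e\text{ pivotal})$. Let $y$ be an endpoint of $e$. If $\xi_e$ is pivotal and $\xi_e=\kappa$, then $\cA$ occurs, but it fails when $\si_y$ is set to $0$, because this removes $e$ from the positive clusters. Pivotality of $\xi_e$ is independent of its value, so
\[
\P(\xi_e\text{ pivotal})\le C_2\,\P(\si_y\text{ pivotal}).
\]
Now condition on all variables in $\La$ other than $\si_y$. The conditional means of $\one_\cA$ and $\si_y$ are increasing in $(\si,-\si',\xi)$, hence positively correlated. When $\si_y$ is pivotal, the conditional covariance is bounded below by a positive constant, since both $\si_y=0$ and $\si_y=q$ have conditional probability bounded away from $0$. Thus
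\[
\P(\si_y\text{ pivotal})\le C_3\Cov(\one_\cA,\si_y).
\]
Since also $\Cov(\one_\cA,-\si'_y)\ge0$, the bracket in \eqref{covup} is at most
\[
C_4\sum_{y\in\La}\Cov(\one_\cA,\si_y-\si'_y).
\]
By \eqref{tilt}, applied to $\si'$ and in its finite-volume form to $\si$, this last sum is at most the lower right derivative of $\P^s_{x,n}(\cA)$ with respect to $s$. Combining this with \eqref{covlow} and summing over $x\in T$ proves \eqref{diffineq}.

Next, $\psi_n(\ep)\to0$. Indeed, for each fixed $k$,
\[
\limsup_{n\to\infty}\P^\ep_{x,n}(|\cC^+_x|\ge n)\le\P_{h-\ep,h+\ep}(|\cC^+_x|\ge k),
\]
and the right side tends to $0$ as $k\to\infty$. Consequently $L_n=\sum_{k\le n}\psi_k/k$ satisfies $L_n(\ep)=o(\log n)$. Since $\psi_k/S_k\ge\log(S_{k+1}/S_k)$, we get from \eqref{diffineq} that
\[
L_n'\ge c_1\log S_{n+1}-4c_1L_n.
\]
Fix $\ep/2<s_2<s_1<\ep$. The integral of the derivative of a non-decreasing function is at most its increment, so integration over $[s_1,\ep]$ yields
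\[
c_1(\ep-s_1)\log S_{n+1}(s_1)\le(1+4c_1\ep)L_n(\ep)=o(\log n).
\]
Hence $S_n(s_1)\le\sqrt n$ for large $n$. Dividing \eqref{diffineq} by $\psi_n$ and integrating over $[s_2,s_1]$ gives, for such $n$,
\[
\psi_n(s_2)\le|T|\exp\big(-c_1(s_1-s_2)(\sqrt n-4)\big).
\]
(If $\psi_n(s_2)=0$, this is trivial.) So $S_n(s_2)$ is bounded in $n$. A final integration, over $[\ep/2,s_2]$, gives the exponential bound.
\end{proof}

\section{Proof of Theorem \ref{main}}

{\it Proof of (b).} Suppose that $m$ is continuous at $h$, that $\chi(h)<\infty$, and that \eqref{jump} fails. We show that $h$ is regular. By Lemma \ref{split}, for each $R$,
\[
\liminf_{a\uparrow h}\eta_R(a)+\liminf_{b\downarrow h}\eta_R(b)
=\chi(h-)+\chi(h+)-2\chi(h)+2\eta_R(h).
\]
Since $\eta_R(h)\to0$, we can fix $R$ such that this is less than $1/D$. As $m$ is continuous at $h$, there are then $a<h<b$ that satisfy \eqref{critcond}. Proposition \ref{crit} gives $\theta(a,b)=0$, and hence $\theta(h-\ep,h+\ep)=0$ for $\ep=\min(h-a,b-h)$. So Proposition \ref{tails} applies. Put $I=(h-\ep/2,h+\ep/2)$.

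Let $h'\in I$, and take independent $\si\sim\mu^+_{B(x,2n),h'}$ and $\si'\sim\mu_{h'}$. If $|\cC_x|<n$, then $\cC_x\subset B(x,2n)$, and by Lemma \ref{swap} the exchange on $\cC_x$ preserves probabilities. This event therefore contributes nothing to $\E t_x$, and by \eqref{incr}
\[
\mu^+_{B(x,2n),h'}(\si_x)-\mu_{h'}(\si_x)=\E t_x\le q\,\P(|\cC^+_x|\ge n)\le q\,\psi_n(\ep/2).
\]
This proves \eqref{reg1}; odd radii follow by monotonicity in the volume.

For any $a',b'\in I$, in either order, \eqref{incr} gives $\P_{a',b'}(|\cC_x^+|\ge n)\le\psi_n(\ep/2)$. Interchanging the two copies gives the same bound for negative clusters. So, with suitable constants,
\begin{equation}\label{ctail}
\P_{a',b'}(|\cC_x|\ge n)\le Ce^{-cn}\qquad(a',b'\in I,\ x\in V,\ n\ge1).
\end{equation}
Under $\P_{h',h'}$, the exchange on $\cC_x$ reverses the sign of $t_xt_y$ when $y\notin\cC_x$. Hence
\begin{equation}\label{covrep}
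\Cov_{h'}(\si_x,\si_y)=\tfrac12\E[t_xt_y]=\tfrac12\E[t_xt_y\one\{y\in\cC_x\}].
\end{equation}
The sum of this over $y\notin B(x,n)$ is at most $q^2\,\E[\,|\cC_x|\one\{|\cC_x|>n\}]$. Now \eqref{ctail} gives \eqref{reg2}. \qed

\medskip\noindent
{\it Proof of (a).} Let $h$ be regular. By \eqref{reg1}, near $h$ the function $m$ is a uniform limit of continuous functions. So $m$ and all local expectations are continuous near $h$. By \eqref{reg2}, $\chi$ is finite and continuous there as well. The proof of (b) therefore applies, and \eqref{ctail} holds on an open interval $I\ni h$, on which we may assume that $m$ is continuous.

Let $g$ be a function of the spins in a finite set $A$. Let $\cC(A)$ be the union of the clusters that meet $A$, and let $w(A)=\sum_{y\in\cC(A)}t_y$. The exchange on $\cC(A)$ reverses the signs of $g(\si)-g(\si')$ and of $w(A)$. So Lemma \ref{swap} gives, for $a<b$ in $I$,
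\[
\mu_b(g)-\mu_a(g)=\E_{a,b}\Big[\big(g(\si)-g(\si')\big)\tanh\frac{(b-a)w(A)}2\Big].
\]
Divide by $b-a$ and let $a,b\to h'\in I$. On $\{|\cC(A)|\le n\}$ the integrand is a local function, and by \eqref{ctail} the remaining part is uniformly small for large $n$. We conclude that $\mu_{h'}(g)$ is continuously differentiable on $I$, with
\begin{equation}\label{deriv}
\frac d{dh'}\mu_{h'}(g)=\tfrac12\E_{h',h'}\big[(g(\si)-g(\si'))w(A)\big]=\E_{h',h'}\big[g(\si)w(A)\big].
\end{equation}
For $g=\si_x$, together with \eqref{covrep}, this shows that $m'=\chi$ on $I$.

For higher derivatives we iterate \eqref{deriv}. Fix $x$, and consider a function $\Phi$ of $k$ independent copies $\si^1,\dots,\si^k$ with law $\mu_{h'}$ and of finitely many independent families of edge variables. Call $\Phi$ \emph{tame} if there is a random finite connected set $Z\ni x$, defined in terms of the same variables, such that:
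\begin{itemize}
\item for each $A$, both $\one\{Z=A\}$ and $\Phi_A:=\Phi\one\{Z=A\}$ depend only on the variables in $A$;
\item $|\Phi|$ is bounded by a polynomial in $|Z|$;
\item each moment of $|Z|$ is bounded, uniformly in $h'\in I$.
\end{itemize}
The function $\si_x$ is tame. It thus suffices to show that, for tame $\Phi$, the derivative of $\E\Phi$ is the expectation of another tame function.

Give each $\si^i$ a new independent partner and new edge variables. Let $\cC^i(A)$ and $w^i(A)$ refer to the $i$th pair. By \eqref{deriv} and the product rule,
\[
\frac d{dh'}\E\Phi_A=\E\Big[\Phi_A\sum_{i=1}^kw^i(A)\Big].
\]
Put $\tilde\Phi=\Phi\sum_iw^i(Z)$, and let $\tilde Z$ consist of $\bigcup_i\cC^i(Z)$ and its neighbours. The first two properties hold for the pair $(\tilde\Phi,\tilde Z)$. If $|Z|\le n$, then $Z\subset B(x,n)$. So \eqref{ctail} and a union bound give
\[
\P\big(|\tilde Z|>k(D+1)n^3\big)\le\P(|Z|>n)+k\,|B(x,n)|\,Ce^{-cn^2}.
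\]
Since $|B(x,n)|$ grows at most exponentially, the third property holds too. These moment bounds also show that the series $\sum_A\E\Phi_A$ and the series of its derivatives converge uniformly on $I$. Hence $\frac d{dh'}\E\Phi=\E\tilde\Phi$, as required. \qed

\medskip\noindent
{\it Proof of Corollary \ref{cor1}.} We begin with (b). If $m$ is discontinuous at $h$, the lower limit in (b) is infinite. The same is true if $\chi(h)=\infty$, by \eqref{tilt}. Otherwise \eqref{jump} holds, and by \eqref{intchi} the lower limit is at least
\[
\tfrac12\big(\chi(h-)+\chi(h+)\big)\ge\chi(h)+\frac1{2D}.
\]

In (a), statement (i) implies (ii) and (iii) by Theorem \ref{main}(a). Statement (ii) implies (i) by Theorem \ref{main}(b), and (iii) implies (i) by what we have just proved.

For (c), the regular fields form an open set by definition. By \eqref{intchi}, $\chi$ is locally integrable. So almost every $h$ is both a continuity point of $m$ and a Lebesgue point of $\chi$ with $\chi(h)<\infty$. At such a point $\chi(h\pm)\le\chi(h)$, so $h$ is regular by Theorem \ref{main}(b). \qed

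\medskip\noindent
{\it Proof of Corollary \ref{cor2}.} Let $G$ be amenable, and let $Z^\pm_{\La,h}$ be the normalizing constants of $\mu^\pm_{\La,h}$. Then $|\log(Z^+_{\La,h}/Z^-_{\La,h})|\le C|\partial\La|$ uniformly in $h$, and
\[
\frac d{dh}\log\frac{Z^+_{\La,h}}{Z^-_{\La,h}}
=\sum_{x\in\La}\big(\mu^+_{\La,h}(\si_x)-\mu^-_{\La,h}(\si_x)\big)
\ge\sum_{x\in\La}\big(\mu_h(\si_x)-\mu^-_h(\si_x)\big).
\]
Integrate over $h$, divide by $|\La|$, and let $\La$ run through a sequence with $|\partial\La|/|\La|\to0$. Every ball of a sufficiently large fixed radius meets every orbit, so each orbit occupies a fraction of these sets that is bounded away from $0$. It follows that the plus and minus magnetizations agree for almost every $h$. Both are continuous on the open complement of $K\cup K^-$, so they agree everywhere on it. For such $h$ we get $\mu_h=\mu_h^-$, which means that the Gibbs measure is unique.

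On any $G$, if $\mu_h=\mu_h^-$, then \eqref{wm} is the sum of \eqref{reg1} and its counterpart for the minus state. For the last statement we use a theorem of Harel and Spinka \cite[Section 2]{HS}. For a strictly positive, monotone, $\Gamma$-invariant specification with finitely many spin values and a unique Gibbs measure, it gives a finitary $\Gamma$-factor representation. The probability that the coding radius at $x$ exceeds $n$ is at most a constant times the total variation distance between the laws of $\si_x$ under $\mu^+_{B(x,n),h}$ and $\mu^-_{B(x,n),h}$. That distance is at most the left side of \eqref{wm}. \qed

\end{document}
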